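# The law of large numbers for increasing subsequences fails at $n^{2/5}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_{n,k}$ be the number of increasing subsequences of length $k$ in a uniform random permutation of size $n$. Pinsky proved that $Z_{n,k}/\mathbb EZ_{n,k}\to1$ for $k\ll n^{2/5}$ and that this fails for $k\gg n^{4/9}$, and he asked for the critical exponent. We prove that the law of large numbers holds if and only if $k=o(n^{2/5})$. For $k\sim cn^{2/5}$, the ratio converges in law to a normalized solution of the stochastic heat equation. Throughout $n^{2/5}\ll k\ll n^{1/2}$, its logarithm is asymptotic to $-k^5/(48n^2)$. The starting point is an identity that Gaetz and Pierson proved in their study of pattern character polynomials.

## 1. Introduction

### 1.1 The problem and previous results

For $1\le k\le n$ we have $\mathbb EZ_{n,k}=\binom nk/k!$. Put
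$$W_{n,k}=\frac{Z_{n,k}}{\mathbb EZ_{n,k}},\qquad \tau=\frac{k^5}{2n^2}.$$
Let $U_n$ be the uniform measure on $S_n$. Let $\mu_{n,k}$ be the law of a uniform permutation after the entries in $k$ random positions have been sorted. Then $W_{n,k}=d\mu_{n,k}/dU_n$, so their total variation distance is
$$\|\mu_{n,k}-U_n\|=1-\mathbb E\min(W_{n,k},1).$$

The best previous results on the law of large numbers are due to Pinsky.

- If $k=o(n^{2/5})$, then $W_{n,k}\to1$ in probability [14].
- If $\limsup k/n^{4/9}=\infty$, then this convergence fails [15].

He asked in [14] for the critical exponent, which these results confine to $[2/5,4/9]$ if it exists. He also showed that the variance of $W_{n,k}$ ceases to vanish at $n^{2/5}$, but this does not decide convergence in probability. Hossein and Starr [9] later found the exponential growth rate of the second moment for $k\asymp\sqrt n$. Finding a necessary and sufficient condition on $k$ was still described as open in May 2026 [16, §2.1].

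### 1.2 Results

**Theorem 1 (sharp threshold).** There are absolute constants $C,c>0$ such that, for all $1\le k\le n$,
$$\mathbb E\sqrt{W_{n,k}}\le C\exp\big(-c\min\{k,\,k^5/n^2\}\big).\tag{1}$$
For any sequence $k=k_n$:

- $W_{n,k}\to1$ in probability if and only if $k/n^{2/5}\to0$;
- $W_{n,k}\to0$ in probability if and only if $k/n^{2/5}\to\infty$.

Let $\mathcal Z$ solve the stochastic heat equation $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\xi$, where $\xi$ is space-time white noise and $\mathcal Z(0,\cdot)=\delta_0$. Put $\mathcal W_T=\sqrt{2\pi T}\,\mathcal Z(T,0)$. Up to a shift, $\log\mathcal W_T$ has the KPZ crossover distribution computed in [3].

**Theorem 2 (critical window).** If $\tau\to T\in(0,\infty)$, then $W_{n,k}\Rightarrow\mathcal W_T$. In particular,
$$\|\mu_{n,k}-U_n\|\to1-\mathbb E\min(\mathcal W_T,1)\in(0,1).$$

For $0<\theta<1$, write $\gamma(\theta)=(\theta-\theta^3)/24$.

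**Theorem 3 (above the threshold).** Suppose $k/n^{2/5}\to\infty$ and $k/\sqrt n\to0$. Then:

(a) $\dfrac{n^2}{k^5}\log W_{n,k}\to-\dfrac1{48}$ in probability;

(b) $\tau^{-1}\log\mathbb EW_{n,k}^\theta\to-\gamma(\theta)$ for every $\theta\in(0,1)$;

(c) $1-\|\mu_{n,k}-U_n\|=\exp\Big(-(1+o(1))\dfrac{k^5}{72\sqrt3\,n^2}\Big)$.

The quantity in (c) is the least possible sum of the two error probabilities in a test for a planted increasing subsequence.

Lifschitz and Pittel [12] proved that $n^{-1/2}\log\sum_kZ_{n,k}$ converges in probability to a constant $a_{\rm LP}$. The first moment gives $a_{\rm LP}\le2$.

**Corollary 4.** $a_{\rm LP}<2$.

The implication from $k=o(n^{2/5})$ to $W_{n,k}\to1$ is Pinsky's. To my knowledge, the other assertions above are new. I do not determine the value of $a_{\rm LP}$ or the second-order fluctuations in Theorem 3(a).

### 1.3 Method and inputs

To compute character coefficients, Gaetz and Pierson [8] count increasing subsequences through $r$ marked fixed points. Cutting at the marked points gives a sum of products of squared binomial coefficients, which they evaluate in closed form.

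The same sum arises when the marked points are shared by two increasing subsequences, as in Pinsky's second moment formula. We use the closed form to compute the exact norm of each term in the orthogonal expansion of a Poisson version of $Z_{n,k}$. These norms converge to the corresponding norms for $\mathcal W_T$. This upgrades an easy weak convergence of kernels to convergence in $L^2$ and gives Theorem 2. For larger $k$, we cut a subsequence into pieces of critical size.

Several techniques come from the theory of directed polymers. Convergence through chaos expansions follows Alberts, Khanin and Quastel [1]; see [6] for a Poisson environment. Coarse graining with fractional moments follows Comets and Vargas [4] and Lacoin [10]. Percolation of good blocks was used by Alexander and Yıldırım [2]. Nakashima [13] obtained the sharp high-temperature free energy of lattice polymers from the continuum model. Those papers concern other models, and we do not apply their theorems.

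Besides standard probability, we use two published estimates.

**(K1)** Das and Tsai [7, Theorem 1.1(a)] prove that $t^{-1}\log\mathbb E(\mathcal Z(2t,0)e^{t/12})^p\to p^3/12$ for every $p>0$. Hence, as $T\to\infty$,
$$T^{-1}\log\mathbb E\mathcal W_T^\theta\to-\gamma(\theta).$$

**(K2)** For every $\varepsilon>0$ and all large $T$,
$$\mathbb P\big(\mathcal W_T\le2e^{-(1/24+\varepsilon)T}\big)\le e^{-T^{3/2}}.$$
This follows from Corwin and Ghosal [5, Theorem 1.1]. Taking their $\delta=1/4$ and their $s$ of order $T^{2/3}$ gives the stronger bound $3\exp(-c_\varepsilon T^{11/6})$.

**Notation.** A *chain* is a finite planar set that increases in both coordinates. Consider a homogeneous Poisson process with an expected $\nu$ points in a rectangle $R$. Let $Z_k(R)$ be its number of $k$-point chains, and put
$$V_k(R)=k!^2\nu^{-k}Z_k(R).$$
This has mean one. The joint law of these variables depends only on $\nu$, so we also write $V_{\nu,k}$. Sections 2–4 treat this Poisson model, and Section 5 returns to permutations.

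## 2. The critical window

### 2.1 The Gaetz–Pierson identity

For $0\le r\le k$, define
$$A_{k,r}=\sum_{\substack{l_0+\dots+l_r=k-r\\ m_0+\dots+m_r=k-r}}\ \prod_{i=0}^r\binom{l_i+m_i}{l_i}^2,\qquad \kappa_r=\frac{\Gamma(r/2+1)}{r!},$$
where the indices are nonnegative integers. The series $\sum_r\kappa_rx^r$ converges for all $x$.

The next lemma is [8, Lemmas 2.5 and 2.6] with their $n$ equal to $2k-r$. We include a short proof.

**Lemma 5.**
$$A_{k,r}=\kappa_r\,\frac{(2k-r)!\ \Gamma(2k-3r/2+1)}{(k-r)!^2\ \Gamma(k-r/2+1)^2}.$$

*Proof.* Write $(x)_j$ for the rising factorial, and let
$$G_\alpha=\big((1-a-b)^2-4ab\big)^{-\alpha}=\sum_j\frac{(\alpha)_j}{j!}(4ab)^j(1-a-b)^{-2\alpha-2j}.$$
Using $(2\alpha)_{2j}=4^j(\alpha)_j(\alpha+\frac12)_j$ and then the Chu–Vandermonde identity, we get
$$[a^lb^m]G_\alpha=\frac{(2\alpha)_{l+m}}{l!\,m!}\sum_j\frac{(-l)_j(-m)_j}{j!\,(\alpha+\frac12)_j}=\frac{(2\alpha)_{l+m}\,(\alpha+\frac12)_{l+m}}{l!\,m!\,(\alpha+\frac12)_l\,(\alpha+\frac12)_m}.$$
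At $\alpha=\frac12$ this equals $\binom{l+m}l^2$. Hence $A_{k,r}$ is the coefficient of $(ab)^{k-r}$ in $G_{1/2}^{r+1}=G_{(r+1)/2}$, which is the stated expression. ∎

### 2.2 The orthogonal expansion

A *uniform $k$-chain* in $[0,1]^2$ consists of the points $P_i=(X_{(i)},Y_{(i)})$, formed from the order statistics of two independent uniform samples of size $k$. Let $\rho_{k,r}$ be its $r$-point correlation function:
$$\int\phi\,\rho_{k,r}=\mathbb E\sum_{i_1,\dots,i_r\text{ distinct}}\phi(P_{i_1},\dots,P_{i_r}).$$
Set $\rho_{k,0}=1$, and $\rho_{k,r}=0$ for $r>k$. The chaos expansion of a Poisson U-statistic [11, Chapter 12] gives
$$V_{\nu,k}=\sum_{r\ge0}\frac{\nu^{-r}}{r!}I_r(\rho_{k,r}).\tag{2}$$
Here $I_r$ is the $r$-fold compensated Poisson integral. Integrals of different orders are orthogonal, and $\mathbb EI_r(f)^2=r!\,\nu^r\|f\|^2$ for symmetric $f$. Norms of kernels are $L^2$ norms with respect to Lebesgue measure.

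**Lemma 6.** For all $k,r$, we have $\|\rho_{k,r}\|^2/r!\le\kappa_r(8k^5)^{r/2}$. For fixed $r$ and $k\to\infty$,
$$\|\rho_{k,r}\|^2/r!\sim\kappa_r(k^5/2)^{r/2}.$$

*Proof.* Assume $r\le k$. The function $\rho_{k,r}$ is symmetric and vanishes unless its arguments form a chain. Order the arguments, and let $(a_i,b_i)$, $0\le i\le r$, be the successive increments from $(0,0)$ through these points to $(1,1)$. Distributing the other $k-r$ points among the $r+1$ gaps gives
$$\rho_{k,r}=k!^2\sum_{l_0+\dots+l_r=k-r}\ \prod_{i=0}^r\frac{(a_ib_i)^{l_i}}{l_i!^2}.$$
Square this expression and apply Dirichlet's integral to the $a_i$ and to the $b_i$. By Lemma 5,
$$\frac{\|\rho_{k,r}\|^2}{r!}=\frac{k!^4A_{k,r}}{(2k-r)!^2}=\kappa_r\Big(\frac{k!}{(k-r)!}\Big)^2\Big(\frac{k!}{\Gamma(k-\frac r2+1)}\Big)^2\frac{\Gamma(2k-\frac{3r}2+1)}{\Gamma(2k-r+1)}.$$
For fixed $r$, the last three factors are asymptotic to $k^{2r}$, $k^r$ and $(2k)^{-r/2}$. For all $r\le k$, they are at most $k^{2r}$, $(2k)^r$ and $(k/2)^{-r/2}$. These bounds follow from $\sqrt{x-1/2}\le\Gamma(x+\frac12)/\Gamma(x)\le\sqrt x$ for $x\ge1$. ∎

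The chaos expansion of the stochastic heat equation (see [1, 3]) and Brownian scaling give
$$\mathcal W_T\overset d=\sum_{r\ge0}\frac{T^{r/4}}{r!}I_r^\xi(g_r).\tag{3}$$
Here $I_r^\xi$ is the multiple Wiener integral on $[0,1]\times\mathbb R$. The kernel $g_r$ is the joint density of $(t_i,B(t_i))_{i\le r}$, where $B$ is a standard Brownian bridge and the $t_i$ are independent uniform times.

Explicitly, let $p_t(u)=(2\pi t)^{-1/2}e^{-u^2/(2t)}$. For $t_1<\dots<t_r$,
$$g_r=p_1(0)^{-1}\prod_{i=0}^rp_{t_{i+1}-t_i}(u_{i+1}-u_i),$$
with endpoints $(t_0,u_0)=(0,0)$ and $(t_{r+1},u_{r+1})=(1,0)$. Since $p_t^2=(4\pi t)^{-1/2}p_{t/2}$, Dirichlet's integral and the duplication formula give
$$\frac{\|g_r\|^2}{r!}=\frac{\sqrt\pi}{2^r\,\Gamma((r+1)/2)}=\kappa_r.\tag{4}$$
In particular, $\mathcal W_T$ has mean one and positive variance.

**Proposition 7.** Suppose $k\to\infty$ and $k^5/(2\nu^2)\to T\in(0,\infty)$. Then $V_{\nu,k}\Rightarrow\mathcal W_T$. If also $k'/k\to1$, then $V_{\nu,k'}-V_{\nu,k}\to0$ in $L^2$.

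*Proof.* Let $\sigma=\sqrt{k/2}$ and $\Phi(x,y)=(x,\sigma(y-x))$. The image of the Poisson process under $\Phi$ has intensity $\nu/\sigma\to\infty$. Extend it to a Poisson process on $[0,1]\times\mathbb R$. Let $J_r$ be its $r$-fold compensated integral multiplied by $(\nu/\sigma)^{-r/2}$, so that $\mathbb EJ_r(f)^2=r!\|f\|^2$.

Define $g_{k',r}=(k'\sigma)^{-r}\rho_{k',r}\circ\Phi^{-1}$, with $\Phi^{-1}$ applied to each argument and the function extended by zero. Then (2) becomes
$$V_{\nu,k'}=\sum_r\frac{\beta^r}{r!}J_r(g_{k',r}),\qquad\beta=k'\sqrt{\sigma/\nu}\to T^{1/4}.$$

We claim that $g_{k',r}\to g_r$ in $L^2$. Fix $t_1,\dots,t_r\in(0,1)$. By the central limit theorem for sample quantiles, the points $\Phi(P_{\lceil k't_i\rceil})$ of a uniform $k'$-chain converge jointly in law to $(t_i,B(t_i))$. Integrate over the $t_i$, noting that repeated indices have total weight $O(1/k)$. This gives
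$$\int\phi\,g_{k',r}\to\int\phi\,g_r$$
for every continuous $\phi$ of compact support. By Lemma 6 and (4),
$$\|g_{k',r}\|^2=(k'^2\sigma)^{-r}\|\rho_{k',r}\|^2\to\|g_r\|^2.$$
So the kernels converge weakly in $L^2$ and their norms converge. The claim follows.

Lemma 6 also gives $\|g_{k',r}\|^2/r!\le C^r\kappa_r$. By orthogonality and dominated convergence,
$$V_{\nu,k'}-\sum_r\frac{T^{r/4}}{r!}J_r(g_r)\to0\quad\text{in }L^2.$$
The series does not depend on $k'$, which proves the second assertion.

For the first assertion, truncate this series. Approximate each remaining $g_r$ in $L^2$ by a symmetric linear combination of indicators of products of pairwise disjoint bounded sets. The isometries make the error arbitrarily small, uniformly in $\nu$ and $k$, and also in (3). The approximating sum is a fixed polynomial in finitely many centered, rescaled Poisson counts. These counts converge jointly to the corresponding values of white noise. Hence the series converges in law to (3). ∎

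All these variables are nonnegative with mean one, so their $\theta$-th moments also converge for $0<\theta<1$. Proposition 7 holds along every admissible sequence. We may therefore use it uniformly over any family on which its hypotheses hold uniformly.

## 3. The upper bound

In Sections 3 and 4, the Poisson process has intensity $\lambda$ on $\mathbb R^2$. We write
$$V=V_k([0,k]^2)=V_{\lambda k^2,k},\qquad\tau=\frac k{2\lambda^2}.$$
This agrees with the earlier definition of $\tau$ when $n=\lambda k^2$. Let $\pi_s(j)=e^{-s}s^j/j!$. For a rectangle $R$ with sides $s,t$,
$$\lambda^{-j}e^{-s-t}Z_j(R)=\pi_s(j)\pi_t(j)V_j(R).\tag{5}$$

**Proposition 8.** Fix $\theta\in(0,1)$ and $0<\varepsilon<\gamma(\theta)$. There are $\lambda_0,C_0$ such that, for all $\lambda\ge\lambda_0$ and $k\ge1$,
$$\mathbb EV^\theta\le C_0e^{-(\gamma(\theta)-\varepsilon)\tau}.$$

*Proof.* The constants $C,c$ in this proof depend at most on $\theta$.

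**Step 1: chains of all lengths.** For a rectangle $R$ with sides $s,t$, put $a=\sqrt{st}$ and
$$\Xi(R)=\sum_{j\ge0}\lambda^{-j}Z_j(R),\qquad\bar\Xi(R)=\frac{\Xi(R)}{\mathbb E\Xi(R)},$$
where $Z_0=1$. Stirling's formula gives, for $a\ge1$,
$$\mathbb E\Xi(R)=e^{2a}\sum_j\pi_a(j)^2\asymp a^{-1/2}\exp\big(s+t-(\sqrt s-\sqrt t)^2\big).\tag{6}$$
The variable $\bar\Xi(R)$ is an average of the $V_j(R)$ with weights proportional to $\pi_a(j)^2$. These weights are at most $C\pi_a(j)$, so the total weight of $|j-a|>a^{2/3}$ tends to zero as $a\to\infty$. The two assertions of Proposition 7, with $\nu=\lambda a^2$, now give
$$\mathbb E\bar\Xi(R)^\theta\to\mathbb E\mathcal W_T^\theta\qquad\text{if }\lambda\to\infty\text{ and }\frac a{2\lambda^2}\to T\in(0,\infty).\tag{7}$$

**Step 2: freeing the length and the endpoint.** For $s<t$ and $y\in\mathbb R$, define the random measure
$$K_{s,t}(y,\cdot)=\sum_\omega\lambda^{-|\omega|}e^{-(t-s)-(h(\omega)-y)}\,\delta_{h(\omega)}.$$
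The sum is over Poisson chains $\omega$ in $(s,t]\times(y,\infty)$. Here $h(\omega)$ is the height of the last point, and $h(\emptyset)=y$.

Cutting a chain at a vertical line shows that $K_{s,t}K_{t,t'}=K_{s,t'}$. Kernels of disjoint strips are independent, and their laws are translation invariant.

The expected contribution of chains of size $j\ge1$ is $\pi_{t-s}(j)\pi_{h-y}(j-1)\,dh$. Thus $\mathbb EK_{s,t}(y,\cdot)$ is the law of $y+S_{t-s}$, where $S$ is a rate-one compound Poisson process with standard exponential jumps. In particular,
$$\mathbb Ee^{\alpha(S_t-t)}=e^{t\alpha^2/(1-\alpha)}\qquad(\alpha<1).\tag{8}$$

Put $M_t=K_{0,t}(0,\mathbb R)$, and let $\mathcal F_t$ be generated by the points with abscissa at most $t$. For $0<t<k$, (5) gives
$$\pi_k(k)^2\,\mathbb E[V\mid\mathcal F_t]=\sum_\omega\lambda^{-|\omega|}e^{-t-h(\omega)}\,\pi_{k-t}(k-|\omega|)\,\pi_{k-h(\omega)}(k-|\omega|).$$
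This sum is over chains in $(0,t]\times(0,k)$ with at most $k$ points.

Stirling's formula gives $\pi_s(j)\le C\min\{s^{-1/2},(j+1)^{-1/2}\}$. Therefore
$$\pi_s(j)\pi_{s'}(j)\le\frac{C\pi_s(j)}{\sqrt{j+1}}=C\sqrt{\frac{\pi_s(j)\pi_s(j+1)}s}\le\frac Cs.$$
Since $\pi_k(k)^2\ge c/k$, conditional Jensen yields
$$\mathbb EV^\theta\le C\Big(\frac k{k-t}\Big)^\theta\,\mathbb EM_t^\theta.\tag{9}$$

**Step 3: coarse graining.** Fix $L\ge1$. Set $\ell=2L\lambda^2$, $K=K_{0,\ell}$, and $H_d=[d\lambda,(d+1)\lambda)$ for $d\in\mathbb Z$. Define
$$q_d=\sup_\zeta\mathbb E\big(\zeta K(H_d)\big)^\theta,$$
where $\zeta$ ranges over deterministic probability measures on $H_0$.

Decompose $M_{m\ell}$ according to the cells $H_{i_1},\dots,H_{i_m}$ that contain the current height at times $\ell,\dots,m\ell$. By successive conditioning, the $\theta$-th moment of each term is at most $\prod_jq_{i_j-i_{j-1}}$, where $i_0=0$. Subadditivity of $x^\theta$ gives
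$$\mathbb EM_{m\ell}^\theta\le\Big(\sum_dq_d\Big)^m.\tag{10}$$

For $\lambda\ge2$, Jensen's inequality and (8) with $\alpha=\pm1/\lambda$ give
$$q_d\le\mathbb P(|S_\ell-d\lambda|\le\lambda)^\theta\le\exp\big(\theta(4L+1-|d-\ell/\lambda|)\big).$$
Hence
$$\sum_{|d-\ell/\lambda|>5L}q_d\le Ce^{-\theta L}.\tag{11}$$

**Step 4: the remaining cells.** Suppose $|d-\ell/\lambda|\le5L$. Put $b=d\lambda$ and $H^+=[b,b+2\lambda]$. We let $\lambda\to\infty$ with $L$ fixed, so $b\sim\ell$ and eventually $b>2\lambda$.

Let $\zeta_s$ be the translate of $\zeta$ by $s\in[0,\lambda]$. Then $\zeta K(H_d)$ has the same law as $\zeta_sK(H_d+s)$, which is at most $\zeta_sK(H^+)$. The average of $\zeta_s$ over $s$ is supported in $[0,2\lambda]$ and has density at most $1/\lambda$. By concavity,
$$q_d\le\mathbb E\Big(\frac1\lambda\int_0^{2\lambda}K(y,H^+)\,dy\Big)^\theta\le\mathbb EY^\theta,\tag{12}$$
where
$$Y=\sum_\omega w_\omega,\qquad w_\omega=\lambda^{-|\omega|-1}e^{-\ell-h(\omega)+u(\omega)}.$$
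This sum is over nonempty chains in $(0,\ell]\times(0,\infty)$ with $h(\omega)\in H^+$. The number $u(\omega)$ is the minimum of $2\lambda$ and the height of the first point.

We compare $Y$ with a rectangle count by extending chains at both ends. Let
$$R=(-\lambda^2,\ell+\lambda^2)\times(-\lambda^2,b+\lambda^2),$$
$$R_\omega^-=(-\lambda^2,0)\times(-\lambda^2,u(\omega)),\qquad R_\omega^+=(\ell,\ell+\lambda^2)\times(h(\omega),b+\lambda^2).$$
A chain in $R_\omega^-$, the chain $\omega$, and a chain in $R_\omega^+$ together form a chain in $R$. Different triples give different chains, so
$$\Xi(R)\ge\sum_\omega\lambda^{-|\omega|}\,\Xi(R_\omega^-)\,\Xi(R_\omega^+).$$
All sides of $R_\omega^\pm$ are within $2\lambda$ of $\lambda^2$. Thus (6) gives
$$\mathbb E\Xi(R_\omega^-)\ge\frac c\lambda e^{2\lambda^2+u(\omega)},\qquad\mathbb E\Xi(R_\omega^+)\ge\frac c\lambda e^{2\lambda^2+b-h(\omega)},\qquad\mathbb E\Xi(R)\le\frac C\lambda e^{4\lambda^2+\ell+b}.$$
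Consequently
$$\bar\Xi(R)\ge c\sum_\omega w_\omega\,\bar\Xi(R_\omega^-)\,\bar\Xi(R_\omega^+).$$

Condition on the points in $(0,\ell]\times\mathbb R$. For each $\omega$, the two end factors are then independent. By (7), their $\theta$-th moments converge uniformly to $\mathbb E\mathcal W_{1/2}^\theta>0$. On $\{Y>0\}$, apply concavity with the weights $w_\omega/Y$. Taking expectations gives, for large $\lambda$,
$$\mathbb E\bar\Xi(R)^\theta\ge c\,\mathbb EY^\theta.$$
Both sides of $R$ are asymptotic to $2(L+1)\lambda^2$. So (7), (11) and (12) give
$$\limsup_{\lambda\to\infty}\sum_dq_d\le CL\,\mathbb E\mathcal W_{L+1}^\theta+Ce^{-\theta L},$$
with $C$ independent of $L$.

**Step 5: conclusion.** By (K1) and $\gamma(\theta)<\theta$, we can choose $L$ and then $\lambda_0$ so that
$$\sum_dq_d\le e^{-(\gamma(\theta)-\varepsilon/2)L}\qquad(\lambda\ge\lambda_0).$$
Note that $k/\ell=\tau/L$. If $\tau\ge2L$, apply (9) and (10) with $m=\lfloor k/\ell\rfloor-1$ and $t=m\ell$. This gives
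$$\mathbb EV^\theta\le C(\tau/L)^\theta e^{-(\gamma(\theta)-\varepsilon/2)(\tau-2L)},$$
which implies the required bound. If $\tau<2L$, use $\mathbb EV^\theta\le1$ and enlarge $C_0$. ∎

## 4. The lower bounds

**Proposition 9.** Suppose $\lambda\to\infty$ and $\tau=k/(2\lambda^2)\to\infty$. Then, for all $\theta\in(0,1)$ and $\varepsilon>0$,
$$\liminf\tau^{-1}\log\mathbb EV^\theta\ge-\gamma(\theta),\qquad\mathbb P\big(V\ge e^{-(1/24+2\varepsilon)\tau}\big)\to1.$$

*Proof.* Fix $L\ge3$. We first take the limit in the statement and then let $L\to\infty$. The constant $c\in(0,1)$ below is absolute.

**Step 1: blocks.** Choose an even integer $m\sim\tau/L$, and put $\ell=\lfloor k/m\rfloor\sim2L\lambda^2$. Write $k=k_1+\dots+k_m$ with $k_j\in\{\ell,\ell+1\}$, and let $s_j=k_1+\dots+k_j$.

Consider the directed grid with sites
$$(j,i),\qquad0\le j\le m,\quad|i|\le\min(j,m-j),\quad i+j\text{ even},$$
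and edges $(j-1,i)\to(j,i\pm1)$. For $0<j<m$, attach to $(j,i)$ the window
$$D_{j,i}=(s_j,\,s_j+i\sqrt\ell)+[0,\sqrt\ell]^2.$$
Put $D_{0,0}=\{(0,0)\}$ and $D_{m,0}=\{(k,k)\}$. Each window carries its uniform probability measure.

Take points $z=(x_0,y_0)$ and $z'$ in the two windows of an edge from level $j-1$ to level $j$. The rectangle with corners $z,z'$ has sides within $2\sqrt\ell$ of $k_j$, and the sides differ by at most $3\sqrt\ell$. Let $V(z,z')$ be its normalized count of $k_j$-chains. By Proposition 7, uniformly in these choices,
$$V(z,z')\Rightarrow\mathcal W_L.\tag{13}$$

Call a $k_j$-chain in this rectangle *regular* if:

1. its last point is within $L^2$ of $z'$ in each coordinate;
2. each of its points $(x,y)$ satisfies $|(y-x)-(y_0-x_0)|\le5L\sqrt\ell$.

Let $V^*(z,z')$ be the contribution of regular chains to $V(z,z')$. The mean of $V(z,z')-V^*(z,z')$ is the probability that a uniform chain is not regular.

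Both sides of the rectangle are at most $2\ell$, so condition 1 fails with probability at most $2e^{-L^2/2}$. Condition 2 holds if the normalized order statistics $X_{(i)},Y_{(i)}$ are all within $L/\sqrt\ell$ of $i/k_j$. By the Dvoretzky–Kiefer–Wolfowitz inequality, this fails with probability at most $4e^{-2L^2}$. Thus
$$\mathbb E\big[V(z,z')-V^*(z,z')\big]\le6e^{-L^2/2}.\tag{14}$$

**Step 2: gluing.** Fix a directed path from $(0,0)$ to $(m,0)$, and choose $z_j$ in its successive windows. Regular chains in the $m$ rectangles concatenate to a $k$-chain in $[0,k]^2$. That chain determines its pieces. By condition 1, it also confines each $z_j$ to a square of area $L^4$. Writing $Z^*$ for the number of regular chains, we obtain
$$L^{4(m-1)}Z_k([0,k]^2)\ge\int\prod_{j=1}^mZ^*(z_{j-1},z_j)\,dz_1\cdots dz_{m-1}.$$
Multiply by $\lambda^{-k}e^{-2k}$ and apply (5). Each block has $\pi_s(k_j)\pi_t(k_j)\ge c/\ell$. Each interior window has area $\ell$, and $\pi_k(k)^2\le1/\ell$. Hence, for every directed path,
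$$V\ge\Big(\frac c{L^4}\Big)^m\Big\langle\prod_{j=1}^mV^*(z_{j-1},z_j)\Big\rangle,\tag{15}$$
where the brackets average over independent uniform points in its windows.

**Step 3: fractional moments.** Fix a path. For fixed $z_j$, the factors in (15) are independent, since their rectangles have disjoint interiors. Concavity and subadditivity of $x^\theta$, together with (13) and (14), give for large $L$
$$\mathbb EV^\theta\ge\Big[\frac c{L^4}\Big(\mathbb E\mathcal W_L^\theta-(6e^{-L^2/2})^\theta-o(1)\Big)\Big]^m.$$
Take logarithms, use $m/\tau\to1/L$, and let $L\to\infty$. The first assertion follows from (K1).

**Step 4: open paths.** Put $w=e^{-(1/24+\varepsilon)L}$, and call a pair $(z,z')$ *bad* if $V^*(z,z')<w$. By (13), (14) and (K2), for large $L$,
$$\mathbb P\big((z,z')\text{ is bad}\big)\le\mathbb P(\mathcal W_L\le2w)+\frac{6e^{-L^2/2}}w+o(1)\le2e^{-L^{3/2}}.$$
Call an edge *closed* if the proportion of bad pairs in its two windows exceeds $1/16$, and *open* otherwise. By Markov's inequality, each edge is closed with probability at most $\delta=32e^{-L^{3/2}}$.

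Suppose there is an open directed path from $(0,0)$ to $(m,0)$. Call a point in one of its windows *usable* if it forms a bad pair with at most a quarter of the next window. Declare $(k,k)$ usable.

At least three quarters of each window is usable. In particular, $(0,0)$ is usable. From a usable point $z$, at least half of the next window consists of usable points $z'$ for which $(z,z')$ is not bad. The average in (15) is therefore at least $(w/2)^m$. For large $L$ this gives
$$V\ge\Big(\frac{cw}{2L^4}\Big)^m\ge e^{-(1/24+2\varepsilon)\tau}.\tag{16}$$

**Step 5: an open path is likely.** By condition 2, the state of an edge leaving $(j-1,i)$ depends only on the Poisson points in
$$\big\{(x,y):s_{j-1}\le x\le s_j+\sqrt\ell,\ \ |y-x-i\sqrt\ell|\le6L\sqrt\ell\big\}.$$
Two such regions are disjoint if their indices $j$ differ by at least 2, or if their indices $i$ differ by more than $12L$. So each region meets the regions of at most $150L$ edges, including its own. Any $N$ edges therefore include at least $N/(150L)$ with pairwise disjoint regions. The probability that all $N$ are closed is at most $\delta^{N/(150L)}$.

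We finish with a contour argument. Draw $j$ horizontally and $i$ vertically. Let $\mathcal A$ be the set of sites reachable from $(0,0)$ by open directed paths, and suppose $(m,0)\notin\mathcal A$. Let $\mathcal B$ be the component of the complement of $\mathcal A$ that contains $(m,0)$, ignoring edge directions.

The edges between $\mathcal A$ and $\mathcal B$ form a minimal cut. By planar duality, they are crossed by a self-avoiding dual path from the lower boundary of the grid to the upper boundary, with $\mathcal A$ on its left. Each dual step changes $i$ by $\pm1$. An upward step crosses an edge directed from $\mathcal A$ to $\mathcal B$, and such an edge is closed.

The dual path starts at negative height and ends at positive height. If it has $q$ steps, then at least $q/2$ are upward, and its starting height is at least $-q$. There are at most two starting sites at each height. Thus
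$$\mathbb P(\text{no open path})\le\sum_{q\ge1}2q\,4^q\,\delta^{q/(300L)}.$$
This bound does not depend on $m$. It tends to zero as $L\to\infty$, because $\delta^{1/L}\to0$. Together with (16), this proves the second assertion. ∎

## 5. Proofs of the main results

We realize $Z_{n,k}$ as the number of $k$-chains among the first $n$ terms of a sequence of independent uniform points in $[0,1]^2$.

**Lemma 10.** Let $0<\theta<1$.

(a) If $k=o(\sqrt n)$, there are $\nu_\pm\sim n$ and a coupling such that, with probability tending to one,
$$(1-o(1))V_{\nu_-,k}\le W_{n,k}\le(1+o(1))V_{\nu_+,k}.$$

(b) $\mathbb EW_{n,k}^\theta$ is nondecreasing in $n\ge k$.

(c) If $n\ge k^2$, then $\mathbb EW_{n,k}^\theta\le4\,\mathbb EV_{n,k}^\theta$.

(d) For every $\nu>0$, $\ \mathbb EV_{\nu,k}^\theta\le\mathbb EW_{n,k}^\theta+\mathbb P(\mathrm{Poi}(\nu)>n)^{1-\theta}$.

*Proof.* (a) Choose $b_n\to\infty$ with $b_nk/\sqrt n\to0$, and put $\nu_\pm=n\pm b_n\sqrt n$. Use the first $N_\pm$ points, where $N_\pm$ are Poisson with means $\nu_\pm$ and independent of the points. With probability tending to one, $N_-\le n\le N_+$. Chain counts increase when points are added, and all three means are asymptotic to $n^k/k!^2$.

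(b) The variable $W_{n+1,k}$ is the average of the $n+1$ copies of $W_{n,k}$ obtained by deleting one point. Apply concavity.

(c) Let $N$ be Poisson with mean $\nu$. Then $V_{\nu,k}=F_NW_{N,k}$, where
$$F_N=N(N-1)\cdots(N-k+1)/\nu^k$$
and the product $F_NW_{N,k}$ is read as zero when $N<k$. Take $\nu=n$. The event $N\ge n$ has probability at least $1/2$, and on it $F_N\ge1-k^2/(2n)\ge1/2$. Now use (b).

(d) By (b) and $\mathbb EF_N=1$, the event $N\le n$ contributes at most $\mathbb EW_{n,k}^\theta$. On $N>n$, use Hölder's inequality and $\mathbb EV_{\nu,k}=1$. ∎

**Proof of Theorem 2.** By Proposition 7, both bounds in Lemma 10(a) converge in law to $\mathcal W_T$. Hence so does $W_{n,k}$. The total variation distance converges because $\min(x,1)$ is bounded and continuous on $[0,\infty)$. Its limit lies in $(0,1)$ because $\mathcal W_T$ is nonnegative, nonconstant and of mean one. ∎

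**Proof of Theorem 1.** Apply Proposition 8 with $\theta=1/2$ and $\varepsilon=\gamma(1/2)/2$, taking $\lambda_0$ to be a positive integer. If $n\ge\lambda_0k^2$, Lemma 10(c) gives
$$\mathbb E\sqrt{W_{n,k}}\le Ce^{-ck^5/n^2}.$$
If $n<\lambda_0k^2$, Lemma 10(b) gives
$$\mathbb E\sqrt{W_{n,k}}\le\mathbb E\sqrt{W_{\lambda_0k^2,k}}\le Ce^{-ck/\lambda_0^2}.$$
This proves (1).

Every subsequence has a further subsequence on which $\tau\to T\in[0,\infty]$. If $T=0$, then $W_{n,k}\to1$ by [14]. If $0<T<\infty$, Theorem 2 gives a nonconstant limit. If $T=\infty$, then $W_{n,k}\to0$ by (1). Both equivalences follow. ∎

**Proof of Theorem 3.** We begin with (b). The upper bound follows from Proposition 8 and Lemma 10(c), since $\lambda=n/k^2\to\infty$. For the lower bound, apply Proposition 9 and Lemma 10(d) with $\nu=n-n^{7/8}$. The error term is at most $e^{-c(1-\theta)n^{3/4}}$, which is negligible because $\tau=o(\sqrt n)$.

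For (a), Markov's inequality and (b) give
$$\mathbb P\big(W_{n,k}\ge e^{-(1/24-\varepsilon)\tau}\big)\le\exp\big((-\theta\varepsilon+\theta^3/24+o(1))\tau\big).$$
This tends to zero if $\theta^2<24\varepsilon$. Proposition 9 and Lemma 10(a) give the matching lower bound. So $\tau^{-1}\log W_{n,k}\to-1/24$ in probability, which is (a).

For (c), write $W=W_{n,k}$. The function $\gamma$ has its maximum $1/(36\sqrt3)$ at $\theta_*=1/\sqrt3$. Since $\min(W,1)\le W^{\theta_*}$, part (b) gives the upper bound on $\mathbb E\min(W,1)$.

For the lower bound, let $\mathbb Q$ have density $W^{\theta_*}/\mathbb EW^{\theta_*}$. Fix $\varepsilon>0$. By (b) and $\gamma'(\theta_*)=0$, for a small enough fixed $s>0$,
$$\mathbb Q(\pm\log W>\varepsilon\tau)\le e^{-s\varepsilon\tau}\,\frac{\mathbb EW^{\theta_*\pm s}}{\mathbb EW^{\theta_*}}=e^{(-s\varepsilon+O(s^2)+o(1))\tau}\to0.$$
On $\{W>0\}$ we have $\min(W,1)\ge W^{\theta_*}e^{-|\log W|}$. Hence
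$$\mathbb E\min(W,1)\ge(1-o(1))\,e^{-\varepsilon\tau}\,\mathbb EW^{\theta_*}.$$
Since $\varepsilon$ is arbitrary, $\tau^{-1}\log\mathbb E\min(W,1)\to-1/(36\sqrt3)$, which is (c). ∎

**Proof of Corollary 4.** We have $\sqrt{\mathbb EZ_{n,k}}\le n^{k/2}/k!=e^{\sqrt n}\pi_{\sqrt n}(k)$. Applying (1) to the terms with $k\ge\sqrt n/2$ gives
$$\mathbb E\Big(\sum_kZ_{n,k}\Big)^{1/2}\le e^{\sqrt n}\Big[\mathbb P\big(\mathrm{Poi}(\sqrt n)<\sqrt n/2\big)+Ce^{-c\sqrt n/32}\Big]\le C'e^{(1-c')\sqrt n}$$
for some $c'>0$. Markov's inequality gives $a_{\rm LP}\le2-2c'$. ∎
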